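\documentclass[10pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{float}
\usepackage{algorithm,caption}
\usepackage{algpseudocode}
\algtext*{EndWhile}
\algtext*{EndIf}
\usepackage[hidelinks]{hyperref}

\newtheorem{customtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\select}{\textsc{select}}

\title{Failure of Artin's conjecture on $p$-adic forms\\ in every large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a finite extension of $\Q_p$. For every sufficiently large $d$ we construct a form of degree $d$ over $K$, in at least $\exp(d^{1/3}/(\log d)^2)$ variables, that has only the trivial zero. This gives counterexamples to Artin's conjecture of odd degree and of prime degree, and shows that the conjecture is true in only finitely many degrees. The forms imitate a finite procedure that selects a string from a language, one digit at a time, by counting modulo an auxiliary prime.
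\end{abstract}

\tableofcontents

\section{Introduction}

For a field $K$, let $n_d(K)$ be the supremum of the number of variables in a form of degree $d$ over $K$ with only the trivial zero. Lang proved that $n_d(\F_q((t)))=d^2$ \cite{Lang}, and Artin conjectured the same value for $p$-adic fields, that is, for finite extensions of $\Q_p$. For these fields $n_d(K)$ is finite \cite{Brauer} and at least $d^2$, with equality for $d\le 3$. Ax and Kochen proved that $n_d(\Q_p)=d^2$ once $p$ is large in terms of $d$ \cite{AxKochen}. The conjecture itself was refuted in 1966 by Terjanian, with a quartic form in $18$ variables over $\Q_2$ \cite{Terjanian}. Arkhipov and Karatsuba \cite{AK}, Lewis and Montgomery \cite{LM} and Brownawell \cite{Brownawell} later showed that $n_d(\Q_p)\ge\exp(d^{1-o(1)})$ along a sequence of degrees, and Alemu showed that $n_d(K)$ has no polynomial bound for any $p$-adic field \cite{Alemu}.

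All of these counterexamples have even degree. Whether there is one of odd degree has remained open; it is Question 1 in Heath-Brown's survey \cite{HBsurvey}. The broader problem of finding the degrees in which the conjecture is true heads the list of questions in \cite{HBzeros}. Recent work on odd degrees has gone in the positive direction. It confirms the conjecture in degree $5$ when the residue field has more than nine elements \cite{Dumke}, and treats degrees $7$ and $11$ for large residue fields \cite{BK}. We show that the conjecture fails, by a wide margin, in every large degree.

\begin{customtheorem}\label{thm:main}
Let $K$ be a finite extension of $\Q_p$. For every sufficiently large integer $d$,
$$n_d(K)\ge \exp\left(\frac{d^{1/3}}{(\log d)^2}\right).$$
In particular, Artin's conjecture fails over $K$ in all but finitely many odd degrees and in all but finitely many prime degrees.
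\end{customtheorem}

To our knowledge, no lower bound beyond $d^2$ was previously available for any odd $d$. The forms can be defined over number fields, so we also obtain a superpolynomial lower bound for the number of variables needed in Birch's theorem on rational forms of odd degree \cite{Birch} (Corollary \ref{cor:number fields}).

Theorem \ref{thm:main} is derived from a statement about systems of forms. The constant $c_K$ in it is the integer defined in \eqref{eq:constants}.

\begin{theorem}\label{thm:systems}
Let $L\ge 41$ and $d\ge c_KL^3$ be integers. There is a system of at most $c_KL^5$ forms of degree $d$ over $K$, in $2^L$ variables, with no common non-trivial zero in $K$.
\end{theorem}

Because the constant is explicit, we can say where the failure begins, and we can bound from below the set of exceptional primes in the theorem of Ax and Kochen.

\begin{theorem}\label{thm:explicit}
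The following hold.
\begin{enumerate}
\item We have $n_d(\Q_2)>d^2$ for every $d\ge 10^{34}$.
\item For every sufficiently large $d$, we have $n_d(\Q_p)>d^2$ for all primes $p\le d^{1/27}$.
\end{enumerate}
\end{theorem}

The strategy loosely resembles Lisinski's proof that tame Hahn fields are decidable with a constant for $t$ \cite{Lisinski}. There, the existence of a zero is turned into a finite computation: following Kedlaya \cite{Kedlaya}, the support of a series is regarded as a language of digit strings, which an automaton reads one digit at a time. We make the translation in the opposite direction, from a computation to an equation. No theorem of \cite{Lisinski} or \cite{Kedlaya} is used.

More precisely, we index the variables by binary strings, so that the unit coordinates of a vector form a language. Its size is not divisible by some small prime $\ell$. Counting modulo $\ell$ then selects one of its strings, digit by digit, and the selection is described by integer polynomials of low degree. From them we form a weighted sum of roots of unity attached to the coordinates. This sum is an odd function of the vector, but it is a unit modulo $\ell$, so it cannot vanish. As a non-zero algebraic integer of moderate size, it has small $p$-adic valuation. A polynomial approximation of modest degree therefore cannot vanish either. The power sums of \cite{AK,LM,Brownawell} are then used to make this polynomial homogeneous.

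\section{Preliminaries}

\subsection{Valued fields}

From now on $K$ is a finite extension of $\Q_p$, with valuation $v$ normalised by $v(K^\times)=\Z$. We write $\Oo$ for its valuation ring, $\pi$ for a uniformiser, $q$ for the size of the residue field, and $e=v(p)$. A vector in $\Oo^n$ is \textbf{primitive} if at least one of its coordinates is a unit. We fix the integers
\begin{equation}\label{eq:constants}
\theta=(q-1)q^{3e-1},\quad s=v(\theta)+e+1,\quad \kappa=3(s+1)q^s,\quad c_K=3\kappa e\theta^3 .
\end{equation}
The number $\theta$ is the order of $(\Oo/p^3\Oo)^\times$, and $\theta\ge\max\{4,3e\}$. Hence, for $x\in\Oo$,
\begin{equation}\label{eq:theta}
x^\theta\in 1+p^3\Oo \ \text{ if $x$ is a unit},\qquad x^\theta\in p^3\Oo\ \text{ otherwise}.
\end{equation}
For $K=\Q_p$ we have $\theta=(p-1)p^2$ and $s=4$, so $c_K<45p^{13}$. For $K=\Q_2$ we have $c_K=46080$.

\begin{lemma}\label{lem:binomial}
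Let $b$ be a non-zero integer with $v(b)=v(\theta)$. Then $\binom{1/b}{i}\pi^{si}\in\pi^i\Oo$ for all $i\ge0$. For $\epsilon\in\pi^s\Oo$, the series $\sum_i\binom{1/b}{i}\epsilon^i$ converges to a unit whose $b$-th power is $1+\epsilon$. In particular, $(\Oo^\times)^b$ has index at most $q^s$ in $\Oo^\times$.
\end{lemma}

\begin{proof}
The number $b^i\,i!\binom{1/b}{i}$ is an integer and $v(i!)\le ei$. So the valuation of $\binom{1/b}{i}$ is at least $-i(v(\theta)+e)=i-si$. This proves the first claim, and shows that the series converges to an element of $1+\pi\Oo$. Its $b$-th power is $1+\epsilon$ because this holds for the formal power series. Thus $1+\pi^s\Oo\subset(\Oo^\times)^b$, which gives the bound on the index.
\end{proof}

\subsection{Anisotropic forms}

A system of forms over $K$ is \textbf{anisotropic} if it has no common non-trivial zero in $K$. It suffices to test this on primitive vectors. We allow the zero polynomial as a member of a system, in any degree.

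\begin{definition}
For $n\ge1$, let $\delta(n)$ be the least positive integer such that for every $d\ge\delta(n)$ there is an anisotropic form of degree $d$ in $n$ variables over $K$.
\end{definition}

Setting variables equal to zero preserves anisotropy, and the norm form of an extension of $K$ of degree $d$ is anisotropic in $d$ variables. Hence $\delta$ is well defined and non-decreasing, and $\delta(n)\le n$. The next lemma uses the classical device of substituting a system into an anisotropic form, as in \cite{Lang}.

\begin{lemma}\label{lem:composition}
Suppose that for every $d\ge d_0$ there is an anisotropic system of at most $r$ forms of degree $d$ in $n$ variables. With $t=\delta(r)$, we have
$$\delta(n)\le(2t+1)d_0+t^2.$$
\end{lemma}

\begin{proof}
Let $j,j'\ge d_0$. Substitute an anisotropic system of degree $j$, padded with zeros, into an anisotropic form of degree $t$ in $r$ variables. The result is an anisotropic form of degree $tj$ in $n$ variables. In the same way we get one of degree $(t+1)j'$. Their product is anisotropic of degree $tj+(t+1)j'$.

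Every integer $m\ge t^2$ is a combination of $t$ and $t+1$ with non-negative integer coefficients: if $m=\alpha t+\beta$ with $0\le\beta<t$, then $m=(\alpha-\beta)t+\beta(t+1)$. So every integer which is at least $(2t+1)d_0+t^2$ is of the form $tj+(t+1)j'$ with $j,j'\ge d_0$.
\end{proof}

\subsection{Polynomial approximation}

The two approximation lemmas below are of a familiar kind; compare the work of Amice on locally analytic functions \cite{Amice} and Wilson's lemma on periodic functions modulo prime powers \cite{Wilson}. We prove them in the form we need. Only the values of the polynomials on $\Oo$ matter, and their coefficients need not be integral.

\begin{definition}
A function $\phi:\Oo\to\Oo$ is \textbf{admissible} if each coset of $\pi^s\Oo$ contains a point $\alpha$ such that, on this coset,
$$\phi(u)=\sum_{i\ge0}a_i\left(\frac{u-\alpha}{\pi^s}\right)^i\qquad\text{with }a_i\in\pi^i\Oo .$$
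\end{definition}

\begin{lemma}\label{lem:one variable}
Let $\phi$ be admissible and $j\ge1$. There is a polynomial $\phi_j\in K[U]$ of degree at most $\kappa j$ such that $v(\phi(u)-\phi_j(u))\ge j$ for all $u\in\Oo$.
\end{lemma}

\begin{proof}
Let $R$ be the set of the $q^s$ points $\alpha$ in the definition, one for each coset. For $\alpha\in R$ put
$$E_\alpha(U)=\prod_{\alpha'\in R\setminus\{\alpha\}}\frac{U-\alpha'}{\alpha-\alpha'}.$$
If $u\equiv\alpha \pmod{\pi^s}$, every factor of $E_\alpha(u)$ lies in $1+\pi\Oo$. Suppose instead that $u\equiv\alpha''\pmod{\pi^s}$ with $\alpha''\in R\setminus\{\alpha\}$. Then
$$\sum_{\alpha'\ne\alpha''}v(u-\alpha')=\sum_{\alpha'\ne\alpha}v(\alpha-\alpha'),$$
since both sides are the sum of the valuations of the non-zero classes modulo $\pi^s$. Hence $v(E_\alpha(u))=v(u-\alpha'')-v(u-\alpha)\ge1$. So $E_\alpha$ agrees modulo $\pi$ with the indicator function of $\alpha+\pi^s\Oo$.

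Let $J=(s+1)j$ and consider the modulus-amplifying polynomial (compare \cite{BT})
$$I(E)=\sum_{i=J}^{2J-1}\binom{2J-1}{i}E^i(1-E)^{2J-1-i}.$$
In $\Z[E]$, the polynomial $I$ is divisible by $E^J$, and $1-I$ is divisible by $(1-E)^J$. Therefore $I(E_\alpha)$ agrees with the same indicator function modulo $\pi^J$.

Let $P_\alpha$ be the sum of the terms with $i<j$ in the expansion of $\phi$ at $\alpha$. It is congruent to $\phi$ modulo $\pi^j$ on $\alpha+\pi^s\Oo$, and its values on $\Oo$ have valuation at least $-sj$. Since $J-sj=j$, the polynomial
$$\phi_j=\sum_{\alpha\in R}I(E_\alpha)P_\alpha$$
is congruent to $\phi$ modulo $\pi^j$ on all of $\Oo$. Its degree is at most $2Jq^s+j\le\kappa j$.
\end{proof}

For products, the number of factors and the precision contribute additively to the degree.

\begin{lemma}\label{lem:products}
Let $\phi^{(1)},\ldots,\phi^{(m)}$ be admissible and let $C\ge0$ be an integer. There is a polynomial $H\in K[U_1,\ldots,U_m]$ of total degree at most $\kappa(C+m)$ such that
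$$v\left(\phi^{(1)}(u_1)\cdots\phi^{(m)}(u_m)-H(u_1,\ldots,u_m)\right)>C$$
for all $u_1,\ldots,u_m\in\Oo$.
\end{lemma}

\begin{proof}
Take $\phi^{(i)}_j$ from Lemma \ref{lem:one variable}, put $\phi^{(i)}_0=0$, and let $\Delta^{(i)}_j=\phi^{(i)}_{j+1}-\phi^{(i)}_j$ for $j\ge0$. This polynomial has degree at most $\kappa(j+1)$ and maps $\Oo$ into $\pi^j\Oo$. On $\Oo$ we have $\phi^{(i)}=\sum_{j\ge0}\Delta^{(i)}_j$. Multiply these series together and keep the terms
$$H=\sum_{j_1+\cdots+j_m\le C}\Delta^{(1)}_{j_1}(U_1)\cdots\Delta^{(m)}_{j_m}(U_m).$$
Each retained term has degree at most $\kappa(C+m)$, and each omitted term takes values in $\pi^{C+1}\Oo$.
\end{proof}

We will apply this to two functions. Let $\chi:\Oo\to\{0,1\}$ be the indicator function of $\Oo^\times$, which is admissible. The second is an inverse $\theta$-th root.

\begin{lemma}\label{lem:psi}
There is an admissible function $\psi$ such that $x\psi(x^\theta)$ is a $\theta$-th root of unity for every $x\in\Oo^\times$, and is zero for every $x\in\pi\Oo$.
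\end{lemma}

\begin{proof}
If a coset of $\pi^s\Oo$ contains the $\theta$-th power of a unit, choose one such element $\alpha=x_0^\theta$, and on this coset define
$$\psi(u)=x_0^{-1}\sum_{i\ge0}\binom{-1/\theta}{i}\left(\frac{u-\alpha}{\alpha}\right)^i .$$
On all other cosets put $\psi=0$. By Lemma \ref{lem:binomial} with $b=-\theta$, the function $\psi$ is admissible, and $\psi(u)^\theta=u^{-1}$ on the cosets of the first kind. If $x$ is a unit, then $x^\theta$ lies in such a coset. If $x\in\pi\Oo$, it does not.
\end{proof}

\subsection{Power sums}

The following lemma is a version of the interpolation argument in \cite{AK,LM,Brownawell,Alemu}, with weaker constants and a short proof. It only produces forms whose degree is divisible by $\theta$.

\begin{lemma}\label{lem:power sums}
Let $n<2^M$ and $T\ge4M$ be positive integers. There is a set $\G_T$ of at most $M$ forms of degree $\theta T$ in $\Z[X_1,\ldots,X_n]$ such that, for every primitive $x\in\Oo^n$, some $g\in\G_T$ satisfies $v(g(x))<6eM$.
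\end{lemma}

\begin{proof}
Put $S_k=X_1^{\theta k}+\cdots+X_n^{\theta k}$ and $k_0=\lceil T/2\rceil-M\ge M$. We take
$$\G_T=\{S_kS_{T-k}\mid k_0\le k<k_0+M\}.$$
The $2M$ indices $k$ and $T-k$ that occur here are distinct and lie in $[k_0,k_0+2M]$.

Suppose that $x$ is primitive and that $v(g(x))\ge6eM$ for all $g\in\G_T$. Choosing one factor from each product gives a set $\mathcal K$ of $M$ integers in $[k_0,k_0+2M]$ such that $S_k(x)\in p^{3M}\Oo$ for all $k\in\mathcal K$. Consider the Lagrange coefficients
$$\beta_k=\prod_{k'\in\mathcal K\setminus\{k\}}\frac{k'}{k'-k}\qquad(k\in\mathcal K).$$
They satisfy $\sum_k\beta_kP(k)=P(0)$ for every polynomial $P$ of degree less than $M$. The denominator of $\beta_k$ divides $(k-k_0)!\,(k_0+2M-k)!$, which divides $(2M)!$. So $\beta_k\in p^{-2M}\Oo$, and consequently
\begin{equation}\label{eq:small}
\sum_{k\in\mathcal K}\beta_kS_k(x)\in p^M\Oo .
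\end{equation}

We now compute this sum one coordinate at a time, using \eqref{eq:theta}. If $x_i$ is not a unit, then $x_i^{\theta k}\in p^{3M}\Oo$ for $k\in\mathcal K$, so $x_i$ contributes an element of $p^M\Oo$. If $x_i$ is a unit, write $x_i^\theta=1+\epsilon$ with $\epsilon\in p^3\Oo$. Its contribution is
$$\sum_{j\ge0}\epsilon^j\sum_{k\in\mathcal K}\beta_k\binom kj .$$
The term with $j=0$ equals $1$, the terms with $0<j<M$ vanish, and the remaining terms lie in $p^M\Oo$. Hence \eqref{eq:small} says that $p^M$ divides the number of unit coordinates of $x$. This is impossible, since that number lies between $1$ and $n<2^M$.
\end{proof}

\subsection{Strings and languages}

Let $\Sigma=\{0,1\}$ and let $\Sigma^L$ be the set of strings of length $L\ge1$. By a \textbf{language} we mean a subset $\W$ of $\Sigma^L$. For a string $\tau$ of length at most $L$, let $N_\tau(\W)$ be the number of strings in $\W$ that begin with $\tau$. For a prime $\ell$, consider the following procedure. It is the usual binary search driven by a modular count, familiar from complexity theory.

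\begin{algorithm}[H]
\caption*{$\select_\ell(\W)$}
\begin{algorithmic}
\State $\tau\gets$ the empty string
\While{$\tau$ has length less than $L$}
  \If{$N_{\tau0}(\W)\not\equiv0\pmod\ell$}
    \State $\tau\gets\tau0$
  \Else
    \State $\tau\gets\tau1$
  \EndIf
\EndWhile
\State \Return $\tau$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:select}
If $\ell$ does not divide $|\W|$, then $\select_\ell(\W)\in\W$.
\end{lemma}

\begin{proof}
The condition $N_\tau(\W)\not\equiv0\pmod\ell$ holds at the start. It is preserved at each step, because $N_\tau=N_{\tau0}+N_{\tau1}$. When $\tau$ has length $L$, it says that $\tau\in\W$.
\end{proof}

The procedure is described modulo $\ell$ by polynomials of low degree. Let $Y=(Y_\sigma)_{\sigma\in\Sigma^L}$ be variables.

\begin{lemma}\label{lem:selectors}
There are polynomials $Q_{\ell,\sigma}\in\Z[Y]$, for $\sigma\in\Sigma^L$, of degree at most $(\ell-1)L$ and with the following properties. If $y\in\{0,1\}^{\Sigma^L}$ is the indicator vector of a language $\W$, then
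\begin{enumerate}
\item $Q_{\ell,\sigma}(y)\equiv1\pmod\ell$ for $\sigma=\select_\ell(\W)$, and $Q_{\ell,\sigma}(y)\equiv0\pmod\ell$ for all other $\sigma$;
\item $|Q_{\ell,\sigma}(y)|\le2^{(\ell-1)L^2}$ for all $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N_\tau(Y)$ be the sum of the $Y_\sigma$ over all $\sigma$ beginning with $\tau$. For $\tau$ of length less than $L$, put
$$A_{\tau0}=N_{\tau0}(Y)^{\ell-1},\qquad A_{\tau1}=1-N_{\tau0}(Y)^{\ell-1}.$$
Define $Q_{\ell,\sigma}$ as the product of the $A_\rho$ over the $L$ non-empty prefixes $\rho$ of $\sigma$. By Fermat's little theorem, $A_{\tau i}(y)$ is $1$ modulo $\ell$ if the procedure would append the digit $i$ to $\tau$, and is $0$ modulo $\ell$ otherwise. This gives the first property. The second holds because each factor has absolute value at most $2^{L(\ell-1)}$ at $y$.
\end{proof}

No single prime is suitable for all languages, but a short list of primes is. Several primes are used for a similar purpose in the representation of the OR function in \cite{BBR}.

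\begin{lemma}\label{lem:primes}
If $L\ge41$ and $1\le N\le2^L$, then some prime $\ell\le L$ does not divide $N$.
\end{lemma}

\begin{proof}
By \cite[(3.16)]{RS}, we have $\sum_{\ell\le L}\log\ell>L(1-1/\log L)$ for $L\ge41$. The right hand side exceeds $L\log2$, so the product of these primes exceeds $N$.
\end{proof}

\section{Anisotropic forms of large degree}

In Sections \ref{sec:polynomials} and \ref{sec:systems} we fix $L\ge41$ and $n=2^L$. The $n$ variables $X=(X_\sigma)$ are indexed by $\Sigma^L$. Put
$$D_0=1+2\kappa e\theta^2L^3 .$$

\subsection{Polynomials without a common primitive zero}\label{sec:polynomials}

We first carry out the construction without asking for homogeneity.

\begin{theorem}\label{thm:polynomials}
There are polynomials $F_\ell\in K[X]$, one for each prime $\ell\le L$, with the following properties.
\begin{enumerate}
\item Every monomial occurring in $F_\ell$ has degree at most $D_0$ and congruent to $1$ modulo $\theta$.
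\item For every primitive $x\in\Oo^n$ there is a prime $\ell\le L$ with $F_\ell(x)\ne0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\zeta$ generate the group of $\theta$-th roots of unity in $K$. For $x\in\Oo^n$, put
$$y_\sigma=\chi(x_\sigma^\theta),\qquad z_\sigma=x_\sigma\psi(x_\sigma^\theta),$$
with $\psi$ as in Lemma \ref{lem:psi}. Then $y$ is the indicator vector of the language
$$\W(x)=\{\sigma\in\Sigma^L\mid x_\sigma\in\Oo^\times\}.$$
The element $z_\sigma$ is a power of $\zeta$ if $\sigma\in\W(x)$, and is zero otherwise. For a prime $\ell\le L$, define
$$\Phi_\ell(x)=\sum_{\sigma\in\Sigma^L}Q_{\ell,\sigma}(y)\,z_\sigma\in\Z[\zeta]\subset\Oo ,$$
and let $C=e\theta L^3$.

We claim that
\begin{equation}\label{eq:claim}
v(\Phi_\ell(x))\le C\qquad\text{whenever $\ell$ does not divide }|\W(x)| .
\end{equation}
Let $\sigma^*=\select_\ell(\W(x))$. By Lemma \ref{lem:select}, $z_{\sigma^*}$ is a root of unity. By Lemma \ref{lem:selectors}, we have $\Phi_\ell(x)\equiv z_{\sigma^*}$ modulo $\ell\Z[\zeta]$. Since $\ell$ is not a unit of $\Z[\zeta]$, it follows that $\Phi_\ell(x)\ne0$. Under every complex embedding of $\Q(\zeta)$, the absolute value of $\Phi_\ell(x)$ is at most
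$$2^L\cdot2^{(\ell-1)L^2}\le2^{L^3}.$$
There are at most $\theta$ such embeddings. So the norm of $\Phi_\ell(x)$ from $\Q(\zeta)$ to $\Q$ is a non-zero integer of absolute value at most $2^{\theta L^3}$, and its valuation is at most $e\theta L^3$. As $\Phi_\ell(x)$ divides its norm in $\Z[\zeta]$, the claim follows.

It remains to approximate $\Phi_\ell$. Write $u=(u_\rho)$ with $u_\rho=x_\rho^\theta$. Then
$$\Phi_\ell(x)=\sum_\sigma x_\sigma\cdot\psi(u_\sigma)\,Q_{\ell,\sigma}\big((\chi(u_\rho))_\rho\big).$$
The factor multiplying $x_\sigma$ is an integer linear combination of products of at most $(\ell-1)L+1\le L^2$ admissible functions, each evaluated at one coordinate of $u$. Apply Lemma \ref{lem:products} to each product and take the same linear combination. This gives a polynomial $H_{\ell,\sigma}(U)$ of degree at most
$$\kappa(C+L^2)\le2\kappa e\theta L^3$$
which is congruent to that factor modulo $\pi^{C+1}$ for all $u\in\Oo^n$. Define
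$$F_\ell(X)=\sum_\sigma X_\sigma\,H_{\ell,\sigma}\big((X_\rho^\theta)_\rho\big).$$
The first property is clear, and $v(F_\ell(x)-\Phi_\ell(x))>C$ for all $x\in\Oo^n$.

If $x$ is primitive, then $1\le|\W(x)|\le2^L$. By Lemma \ref{lem:primes}, some prime $\ell\le L$ does not divide $|\W(x)|$. For this prime, \eqref{eq:claim} gives $v(F_\ell(x))=v(\Phi_\ell(x))\le C$, so $F_\ell(x)\ne0$.
\end{proof}

\begin{remark}
Since $\theta$ is even, each $F_\ell$ is an odd polynomial. The earlier constructions count the unit coordinates, and a count does not change when $x$ is replaced by $-x$. Here the counts only decide which coordinate to read. The argument for \eqref{eq:claim} has no analogue over $\F_q((t))$, where a non-zero integer can vanish in the field.
\end{remark}

\subsection{Anisotropic systems}\label{sec:systems}

The homogeneous components of the $F_\ell$ already form an anisotropic system, but their degrees differ. We use Lemma \ref{lem:power sums} twice to bring them to a common degree: first as a substitute for the constant $1$, and then as a supply of non-vanishing factors.

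\begin{proof}[Proof of Theorem \ref{thm:systems}]
Let $M=L+1$, so that Lemma \ref{lem:power sums} applies with $n=2^L$. Choose $T_0\in\{4M,4M+1\}$ not divisible by $p$, and put $b=\theta T_0$. Let $\Gamma$ be a set of representatives, modulo multiplication by $(\Oo^\times)^b$, of the elements $\gamma\in\Oo$ with $v(\gamma)<6eM$. By Lemma \ref{lem:binomial}, we have $|\Gamma|\le6eMq^s$.

Write $F_\ell^{[j]}$ for the homogeneous component of degree $j$ of $F_\ell$. For a residue class $a$ modulo $b$, let
$$F_{\ell,a}=\sum_{j\equiv a\ (\mathrm{mod}\ b)}F_\ell^{[j]}.$$
By Theorem \ref{thm:polynomials}, for each $\ell$ at most $T_0$ of these polynomials are non-zero. Take a non-zero one and let $D$ be its degree. Then $D\le D_0$ and $D\equiv1\pmod\theta$. For $g\in\G_{T_0}$ and $\gamma\in\Gamma$, define
$$G_{\ell,a,g,\gamma}=\sum_{\substack{j\equiv a\ (\mathrm{mod}\ b)\\ j\le D}}F_\ell^{[j]}\cdot(g/\gamma)^{(D-j)/b}.$$
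As $g$ has degree $b$, this is a form of degree $D$.

These forms have no common primitive zero. Indeed, let $x$ be primitive. By Lemma \ref{lem:power sums}, there are $g\in\G_{T_0}$, $\gamma\in\Gamma$ and $\lambda\in\Oo^\times$ with $g(x)=\gamma\lambda^b$. The vector $x/\lambda$ is primitive, so Theorem \ref{thm:polynomials} provides $\ell$, and then $a$, such that $F_{\ell,a}(x/\lambda)\ne0$. For these choices,
$$G_{\ell,a,g,\gamma}(x)=\sum_{j\equiv a\ (\mathrm{mod}\ b)}F_\ell^{[j]}(x)\lambda^{D-j}=\lambda^DF_{\ell,a}(x/\lambda)\ne0 .$$

Now let $d\ge c_KL^3$, and let $i\in\{1,\ldots,\theta\}$ be congruent to $d$ modulo $\theta$. If $G$ is one of the forms just constructed and $D$ is its degree, then $T=(d-iD)/\theta$ is an integer. It satisfies
$$T\ge3\kappa e\theta^2L^3-D_0=\kappa e\theta^2L^3-1\ge4M .$$
Replace $G$ by the forms $G^ig'$ with $g'\in\G_T$. These have degree $d$. By Lemma \ref{lem:power sums}, at a primitive vector where $G$ is non-zero, one of them is non-zero. Doing this for every $G$ yields an anisotropic system of forms of degree $d$.

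Counting the choices of $\ell$, $a$, $g$, $\gamma$ and $g'$, the number of forms is at most
$$L\cdot(4L+5)\cdot M\cdot6eMq^s\cdot M\le60eq^sL^5\le c_KL^5 . \qedhere$$
\end{proof}

\subsection{Single forms}

Theorem \ref{thm:systems} and Lemma \ref{lem:composition} give, for every $L\ge41$,
\begin{equation}\label{eq:recursion}
\delta(2^L)\le(2t+1)c_KL^3+t^2,\qquad\text{where }t=\delta(c_KL^5).
\end{equation}
The trivial bound $t\le c_KL^5$ turns this into
\begin{equation}\label{eq:first}
\delta(2^L)\le3c_K^2L^8+c_K^2L^{10}\le2c_K^2L^{10}.
\end{equation}
We improve the exponent by feeding this estimate back into \eqref{eq:recursion}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
All implied constants may depend on $K$. Since $\delta$ is non-decreasing, \eqref{eq:first} gives $\delta(n)=O((\log n)^{10})$. Hence $t=O((\log L)^{10})$ in \eqref{eq:recursion}. It follows that $\delta(2^L)=O(L^3(\log L)^{10})$, and so $\delta(n)=O((\log n)^4)$. Using \eqref{eq:recursion} once more, now with $t=O((\log L)^4)$, we obtain
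$$\delta(2^L)=O\big(L^3(\log L)^4\big).$$

Given $d$, let $L=\lceil2d^{1/3}/(\log d)^2\rceil$. Then $\delta(2^L)=O(d/(\log d)^2)$, so $\delta(2^L)\le d$ when $d$ is large. By the definition of $\delta$, this means that $n_d(K)\ge2^L$. The theorem follows, because $2\log2>1$.
\end{proof}

For the explicit statements, \eqref{eq:first} is enough.

\begin{lemma}\label{lem:threshold}
If $d_1\ge2^{20}$ satisfies
$$d_1\ge2c_K^2\,(2\log_2d_1+1)^{10},$$
then $n_d(K)>d^2$ for every $d\ge d_1$.
\end{lemma}

\begin{proof}
The function $d/(2\log_2d+1)^{10}$ is increasing for $d\ge2^{20}$, so every $d\ge d_1$ satisfies the same inequality. Put $L=\lfloor2\log_2d\rfloor+1$. Then $L\ge41$ and $2^L>d^2$, and \eqref{eq:first} gives $\delta(2^L)\le d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
For $K=\Q_2$ we have $2c_K^2<5\cdot10^9$. For $d_1=10^{34}$ we have $(2\log_2d_1+1)^{10}<227^{10}<4\cdot10^{23}$. So Lemma \ref{lem:threshold} proves the first item.

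For $K=\Q_p$ with $p\le d^{1/27}$ we have $2c_K^2<4050\,p^{26}\le4050\,d^{26/27}$. Hence the hypothesis of Lemma \ref{lem:threshold} holds with $d_1=d$ as soon as $d$ exceeds an absolute constant.
\end{proof}

\subsection{Number fields and decidability}

Anisotropy over $K$ is witnessed by a single congruence, so the examples descend to the algebraic part of $K$.

\begin{corollary}\label{cor:number fields}
Let $k$ be a number field. For every sufficiently large $d$ there is a form of degree $d$ over $k$, in at least $\exp(d^{1/3}/(\log d)^2)$ variables, with no non-trivial zero in $k$. In particular, no polynomial in $d$ bounds $n_d(\Q)$ for odd $d$.
\end{corollary}

\begin{proof}
Let $K$ be the completion of $k$ at a finite place. Let $f$ be a form given by Theorem \ref{thm:main}, scaled to have coefficients in $\Oo$. The set of primitive vectors is compact, so there is $B$ such that $v(f(x))<B$ for all primitive $x$. Replace each coefficient of $f$ by an element of $k\cap\Oo$ congruent to it modulo $\pi^B$. The new form satisfies the same bound, so it is anisotropic over $K$ and hence over $k$.
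\end{proof}

For a fixed degree, Artin's conjecture over $\Q_p$ is a first order statement and can be decided. Our bound reduces the question for all degrees to finitely many such decisions.

\begin{corollary}
For each prime $p$, the set $\{d\mid n_d(\Q_p)\le d^2\}$ is finite, and there is an algorithm which computes it from $p$.
\end{corollary}

\begin{proof}
Search for an integer $d_1$ satisfying the hypothesis of Lemma \ref{lem:threshold} for $K=\Q_p$. For each $d<d_1$, the statement that every form of degree $d$ in $d^2+1$ variables has a non-trivial zero is a sentence in the language of rings. By the theorem of Ax--Kochen \cite{AxKochen} and Ershov \cite{Ershov}, the theory of $\Q_p$ is axiomatised by saying that the field has characteristic zero and is henselian, with residue field $\F_p$ and with value group a $\Z$-group whose least positive element is $v(p)$. These axioms are recursive uniformly in $p$, so each of the finitely many sentences can be decided.
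\end{proof}

\begin{remark}
The construction says nothing about small odd degrees such as $5$. Nor do we know whether the exponent $1/3$ in Theorem \ref{thm:main} can be raised to $1-o(1)$, the value reached for special even degrees in \cite{AK,LM,Brownawell}.
\end{remark}

\end{document}
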